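\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\Int}{int}

\begin{document}

\title{A Genus Bound on the Crossing Number of Satellite Knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Freedman and He proved that a satellite of a knot $K$ with winding number $w$ has at least $w^{2}(2g(K)-1)$ crossings. This says nothing when $w=0$. By comparing lengths and areas in the cone on a knot diagram, we prove that a satellite with wrapping number $\eta\ge 2$ has more than $(\eta+1)\,\theta\,(2g(K)-1)$ crossings, where $\theta\ge 1$ is the Thurston norm of the meridian disk class in the pattern exterior. It follows that such a satellite has at least as many crossings as its companion whenever the companion is a torus knot or, more generally, a closed homogeneous braid.
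\end{abstract}

\maketitle

\section{Introduction}

A satellite knot looks more complicated than its companion, but it is difficult to see this in terms of the crossing number $c$. Problem 1.67 on Kirby's list \cite{Kirby} asks whether the crossing number of a satellite is always at least that of its companion. The purpose of this paper is to prove a lower bound which answers the question for a large class of companions, with no assumption on the winding number.

Throughout, $K$ is a non-trivial knot in $S^{3}$ of Seifert genus $g(K)$, $V$ is a closed tubular neighborhood of $K$, and $L$ is a knot in the interior of $V$. The \emph{winding number} $w$ is the class of $L$ in $H_{1}(V)\cong\Z$. The \emph{wrapping number} $\eta$ is the least number of points in which a meridian disk of $V$ meets $L$ transversely, and $L$ is a \emph{satellite} of $K$ if $\eta\ge 1$. We write $\theta$ for the Thurston norm of the class of a punctured meridian disk in the exterior of $L$ in $V$.

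\begin{thm}\label{main}
For any satellite $L$ of $K$ with $\eta\ge 2$,
\[ c(L) > (\eta+1)\,\theta\,\bigl(2g(K)-1\bigr). \]
\end{thm}

\noindent
Under this hypothesis $1\le\theta\le\eta-1$, so one consequence does not refer to the pattern at all.

\begin{cor}\label{sixg}
For any satellite $L$ of $K$ with $\eta\ge 2$,
\[ c(L)\ge 6g(K)-2. \]
\end{cor}

The closest earlier result is the inequality
\[ c(L)\ge w^{2}\bigl(2g(K)-1\bigr) \]
of Freedman and He \cite{FH}, which they deduced from Gabai's theorem on singular surfaces \cite{Gabai}. When $\eta=|w|$, our coefficient is $w^{2}-1$ and their bound is slightly better. In every other case our coefficient is at least $(|w|+3)(|w|+1)$. In particular, Theorem \ref{main} applies when $w=0$, where neither their bound nor the genus of $L$ depends on the companion.

For arbitrary satellites, Lackenby proved that $c(L)\ge 10^{-13}c(K)$ using normal surface theory \cite{Lackenby}. For adequate companions and particular patterns, the Jones polynomial and its colored versions give much sharper information. This goes back to Lickorish and Thistlethwaite \cite{LT}, and was developed for Whitehead doubles by Kalfagianni and Lee \cite{KL} and for cables by Kalfagianni and McConkey \cite{KM}. Adequacy plays no role here. Corollary \ref{sixg} gives $c(L)\ge c(K)$ as soon as $c(K)\le 6g(K)-2$, which leads to the following.

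\begin{cor}\label{classes}
Let $L$ be a satellite of $K$. Then $c(L)\ge c(K)$ in each of these cases:
\begin{itemize}
\item $K$ is a torus knot;
\item $\eta\ge 2$, and $K$ is the closure of a homogeneous braid, for example a positive braid;
\item $\eta\ge 2$, and $K$ has a homogeneous diagram, for example a positive or alternating one, in which every Seifert circle meets at least three crossings.
\end{itemize}
\end{cor}

\noindent
We do not settle the question for all companions. For instance, Theorem \ref{main} gives little for a companion of genus one with many crossings.

In outline, the proof measures the exterior of $L$ against the \emph{curtain} $C(D)$ of a diagram $D$, which is the union of the vertical rays hanging down from $L$. The length of a loop is the number of times it passes through the curtain. The curtain also has a combinatorial area, equal to the number of crossings of $D$. The torus $\partial V$ divides the exterior of $L$ into two parts, and we prove three things about them:

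\begin{itemize}
\item After an isotopy, $\partial V$ cuts the curtain into pieces of non-negative area.
\item In each part there is a cohomology class $\xi$ such that every loop $\gamma$ has length at least an explicit multiple of $|\xi(\gamma)|$.
\item Any such estimate produces a surface dual to a multiple of $\xi$ which is made of pieces of the curtain, with no piece used too often.
\end{itemize}

\noindent
The Thurston norm then bounds the area from below. The first length estimate is the argument of Freedman and He, with the loop theorem used to replace one factor of $|w|$ by $\eta$. Their bound results from applying it to a parallel copy of $L$, and this is why it requires $w\ne 0$. The third step removes the need to find a good loop: it uses the length estimate for all loops at once.

Section \ref{construction} constructs the curtain and cuts it along the companion torus. Section \ref{background} collects the facts we need about the Thurston norm and the loop theorem. Section \ref{lengths} proves the length estimates, and Section \ref{areas} converts length estimates into area estimates. Section \ref{final} deduces the results above and discusses some examples.

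\section{Construction of the curtain $C(D)$}\label{construction}

Let $N(L)\subset\Int V$ be a thin tubular neighborhood of $L$, and set
\[ X=S^{3}\setminus\Int N(L),\qquad T=\partial V,\qquad W=V\setminus\Int N(L),\qquad E=S^{3}\setminus\Int V. \]
Then $X=W\cup_{T}E$. The torus $T$ is incompressible in $E$ because $K$ is non-trivial, and in $W$ because $\eta\ge 1$. Hence it is $\pi_{1}$-injective in $X$. In particular $L$ is non-trivial.

\subsection{Rods and faces}

Write $S^{3}=(S^{2}\times\R)\cup\{\pm\infty\}$, and call the $\R$ direction vertical. Let $D$ be a diagram of $L$ with $n$ crossings. After an ambient isotopy, which carries $V$ along, $L$ lies in $S^{2}\times\R$ and projects to $D$. Let $B$ be a small ball of the form $(S^{2}\times(-\infty,t])\cup\{-\infty\}$, and let $X^{\circ}=X\setminus\Int B$.

\begin{defn}
The \emph{curtain} $C(D)$ is the set of points of $X^{\circ}$ which lie vertically below a point of $L$.
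\end{defn}

The vertical line through a crossing meets $C(D)$ in two arcs, which we call \emph{rods}. The upper rod runs from the over-strand to the under-strand, and the lower rod runs from the under-strand to $\partial B$. The rods cut $C(D)$ into $2n$ \emph{faces}, one for each edge of the $4$-valent graph $D$. The faces have disjoint embedded interiors, although two sides of a face may lie on the same rod.

By a \emph{$k$-gon} we mean a disk whose boundary consists of $k$ \emph{rod sides} alternating with $k$ \emph{free sides}. As is customary in normal surface theory, we give it a combinatorial area, namely $(k-2)/2$. Each face is a $k$-gon whose free sides lie in $\partial X^{\circ}$.

\begin{lem}\label{total}
Every face has non-negative area, and the total area of the faces is $n$.
\end{lem}

\begin{proof}
Consider one end of an edge of $D$. If the edge is part of the under-strand there, its face has one rod side at that end, the lower rod. If it is part of the over-strand, the face has both rods as sides, separated by a free side on the tube around the under-strand. So the area of the face is half the number of ends at which the edge passes over. Each crossing accounts for two such ends.
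\end{proof}

\subsection{Cutting along the companion torus}

The next lemma is the usual normalization procedure for an incompressible surface.

\begin{lem}\label{normal}
The torus $T$ can be isotoped in $X$ so that it is disjoint from $B$, is transverse to the rods and faces, and meets each face only in arcs joining two different rod sides of that face.
\end{lem}

\begin{proof}
Among the tori in $\Int X$ which are isotopic to $T$, disjoint from $B$ and transverse to the rods and faces, choose one which meets the rods in the fewest points. Subject to this, minimize the number of closed curves in which it meets the faces. Call this torus $T$ again.

Suppose that $T$ meets a face in a closed curve. An innermost one bounds a disk $\delta$ in the face with interior disjoint from $T$. By incompressibility, $\partial\delta$ also bounds a disk $\delta'\subset T$. Since $X$ is irreducible, the sphere $\delta\cup\delta'$ bounds a ball in $X$. This ball does not contain $T\setminus\delta'$, because $T$ is $\pi_{1}$-injective. So $T$ is isotopic to $(T\setminus\delta')\cup\delta$. Pushing this torus off the face near $\delta$ contradicts minimality.

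Now suppose that an arc of $T$ in a face has both ends on the same rod side. An outermost such arc cuts off a disk whose interior is disjoint from $T$. Pushing $T$ across this disk removes two intersections with the rod, which again contradicts minimality.
\end{proof}

From now on $T$ is in this position, and $V$, $W$ and $E$ are moved accordingly. The ball $B$ may lie on either side of $T$. The torus cuts the faces into disks, which we call \emph{pieces}. We regard the arcs of $T$ as free sides, so that each piece is a $k$-gon for some $k$.

\begin{defn}
For $Y\in\{W,E\}$, let $\area(Y)$ be the total area of the pieces contained in $Y$.
\end{defn}

\begin{lem}\label{sum}
Every piece has non-negative area, and
\[ \area(W)+\area(E)=n. \]
\end{lem}

\begin{proof}
An arc joining two different rod sides of a $k$-gon cuts it into a $k'$-gon and a $k''$-gon with $k',k''\ge 2$ and $k'+k''=k+2$. Both parts have non-negative area, and the areas add up to the original one. Cut along the arcs of Lemma \ref{normal} one at a time and apply Lemma \ref{total}.
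\end{proof}

\section{Background}\label{background}

\subsection{The Thurston norm}

For a compact oriented surface $S$ with components $S_{i}$, put
\[ \chi_{-}(S)=\sum_{i}\max\{0,-\chi(S_{i})\}. \]
Let $Y$ be a compact oriented $3$-manifold. The \emph{Thurston norm} $\|\xi\|$ of $\xi\in H^{1}(Y;\Z)$ is the minimum of $\chi_{-}(S)$ over properly embedded oriented surfaces dual to $\xi$ \cite{Thurston}. Gabai showed that singular surfaces do no better.

\begin{thm}[{\cite[Corollary 6.18]{Gabai}}]\label{gabai}
Let $S$ be a compact oriented surface and $f:(S,\partial S)\to(Y,\partial Y)$ a continuous map. If $f_{*}[S]$ is Poincar\'e dual to $m\xi$, where $m\in\Z$, then $\chi_{-}(S)\ge |m|\,\|\xi\|$.
\end{thm}

We use two classes. The class $\xi_{E}\in H^{1}(E;\Z)$ sends a loop to its linking number with the core of $V$. It is dual to a Seifert surface, and $\|\xi_{E}\|=2g(K)-1$. The class $\xi_{W}\in H^{1}(W;\Z)$ sends a loop to its class in $H_{1}(V)\cong\Z$. It is dual to a punctured meridian disk, and $\|\xi_{W}\|=\theta$ by definition.

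\begin{lem}\label{theta}
We have $\theta\le\eta-1$, with equality if $\eta=|w|$. If $\eta>|w|$, then $\theta\ge|w|+1$. In particular, $\theta\ge 1$ whenever $\eta\ge 2$.
\end{lem}

\begin{proof}
A meridian disk with $\eta$ punctures gives the upper bound. For the lower bounds, take a surface $S$ realizing $\theta$. We may cap off inessential boundary circles, and join adjacent oppositely oriented boundary circles by annuli, without increasing $\chi_{-}$. Then $\partial S$ consists of one meridian of $V$ and $|w|$ coherently oriented meridians of $L$.

Fill in the latter with meridian disks of $N(L)$. A closed component of the resulting surface is null-homologous in $V$, so by coherence it misses $L$. The remaining component therefore meets $L$ in exactly $|w|$ points. If its genus is $h$, then $\theta\ge 2h+|w|-1$. When $\eta>|w|$ this component is not a disk, so $h\ge 1$.
\end{proof}

Since $\eta\equiv w\pmod 2$, this also justifies the comparison with \cite{FH} made in the introduction.

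\subsection{Singular meridian disks}

The wrapping number is defined using embedded disks, but we will meet singular ones. The following lemma is the loop theorem with a count of intersection points. The count is a discrete form of the area estimate of Meeks and Yau \cite{MY}.

\begin{lem}\label{loop}
Let $\Delta$ be a disk and $f:(\Delta,\partial\Delta)\to(V,T)$ a map transverse to $L$ such that $f|_{\partial\Delta}$ is not null-homotopic in $T$. Then $f^{-1}(L)$ has at least $\eta$ points.
\end{lem}

\begin{proof}
Let $m=|f^{-1}(L)|$. We follow the tower proof of the loop theorem, as presented in \cite[Theorem 3.1]{Hatcher}. We may assume that $f$ is simplicial, that $L$ is a subcomplex, that $f^{-1}(T)=\partial\Delta$, and that the points of $f^{-1}(L)$ have distinct images.

Let $f_{0}=f$, and let $N_{0}$ be a regular neighborhood of its image. If $N_{i}$ has a connected double cover, lift $f_{i}$ to a map $f_{i+1}$ into this cover, and let $N_{i+1}$ be a regular neighborhood of the image of $f_{i+1}$. The process stops at a manifold $N_{r}$ whose boundary components are spheres. At each stage, the image of $f_{i}$ meets the preimage of $L$ transversely in $m$ points. So if the neighborhoods are small, the preimage $L_{r}$ of $L$ in $N_{r}$ consists of $m$ arcs, and it meets $\partial N_{r}$ in $2m$ points.

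The preimage of $T$ in $N_{r}$ is a connected planar surface $F\subset\partial N_{r}$ which is a neighborhood of $f_{r}(\partial\Delta)$. The map $H_{1}(F)\to H_{1}(T)$ is non-zero by hypothesis. The boundary circles of $F$ generate $H_{1}(F)$ and their sum is zero, so at least two of them have non-zero image. These two circles bound disjoint disks in $\partial N_{r}\setminus\Int F$, and one of these disks meets $L_{r}$ in at most $m$ points. Push its interior into $N_{r}$.

Now descend the tower. An embedded disk projects one step down to an immersed disk, whose singularities in general position are double circles and double arcs missing the preimage of $L$. The usual cut-and-paste operations remove these singularities while keeping the boundary homotopically non-trivial in $T$. Each operation builds the new disk from parts of the old one, using each part at most once. It therefore does not increase the number of intersections with the preimage of $L$. At the bottom we obtain a meridian disk of $V$ meeting $L$ in at most $m$ points, so $\eta\le m$.
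\end{proof}

\section{Lengths of loops}\label{lengths}

Call a loop in the interior of $X^{\circ}$ \emph{generic} if it misses $T$, the point $+\infty$ and the rods, and is transverse to the faces. Its \emph{length} $\ell(\gamma)$ is the number of times it crosses $C(D)$. Equivalently, $\ell(\gamma)$ is the number of times $\gamma$ passes under $L$.

\begin{lem}\label{cone}
A generic loop $\gamma$ is the boundary of a map $f:\Delta\to S^{3}$ from a disk, transverse to $L$ and $T$, such that $|f^{-1}(L)|\le\ell(\gamma)$ and no circle of $f^{-1}(T)$ is mapped to a null-homotopic loop in $T$.
\end{lem}

\begin{proof}
The vertical cone from $\gamma$ up to $+\infty$ meets $L$ transversely $\ell(\gamma)$ times. Perturb it to be transverse to $T$. If a circle of $f^{-1}(T)$ is null-homotopic in $T$, redefine $f$ on the subdisk it bounds so that this subdisk maps into $T$, and then push it off $T$. This lowers the number of circles and adds no intersections with $L$. Repeat until no such circle is left.
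\end{proof}

For a map as in Lemma \ref{cone}, write
\[ F_{V}=f^{-1}(V),\qquad F_{E}=f^{-1}(E),\qquad m=|f^{-1}(L)|. \]
The two surfaces meet along circles, so
\begin{equation}\label{euler}
\chi(F_{V})+\chi(F_{E})=1.
\end{equation}
If $f^{-1}(T)$ is non-empty, then the component containing $\partial\Delta$ is not a disk. No other component of $F_{E}$ is a disk either, since $T$ is $\pi_{1}$-injective in $E$. In this case, then,
\begin{equation}\label{outside}
-\chi(F_{E})=\chi_{-}(F_{E})\ge 0.
\end{equation}

We begin with loops inside $V$, following Freedman and He \cite{FH}.

\begin{lem}\label{lengthW}
If $\gamma$ is a generic loop in $W$ with $\xi_{W}(\gamma)\ne 0$, then
\[ \ell(\gamma)>\eta\,\bigl(2g(K)-1\bigr)\,|\xi_{W}(\gamma)|. \]
\end{lem}

\begin{proof}
Let $d=|\xi_{W}(\gamma)|$. The surface $F_{V}$ is a homology in $V$ between $\gamma$ and $f(\partial F_{E})$. The composite
\[ H_{2}(E,T)\xrightarrow{\ \partial\ }H_{1}(T)\longrightarrow H_{1}(V) \]
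is an isomorphism, so $F_{E}$ represents the dual of $\pm d\,\xi_{E}$. In particular $f^{-1}(T)$ is non-empty. By \eqref{euler}, \eqref{outside} and Theorem \ref{gabai},
\[ \chi(F_{V})=1+\chi_{-}(F_{E})\ge 1+d\,\bigl(2g(K)-1\bigr). \]
Hence at least $1+d(2g(K)-1)$ components of $F_{V}$ are disks. None of them contains $\partial\Delta$, so each is bounded by a homotopically non-trivial loop in $T$. By Lemma \ref{loop}, each contains at least $\eta$ points of $f^{-1}(L)$. Thus
\[ \ell(\gamma)\ge m\ge\eta\,\bigl(1+d(2g(K)-1)\bigr). \qedhere \]
\end{proof}

For loops outside $V$, we apply Gabai's theorem on the other side of the torus.

\begin{lem}\label{lengthE}
If $\gamma$ is a generic loop in $E$ with $\xi_{E}(\gamma)\ne 0$, then
\[ \ell(\gamma)>\theta\,|\xi_{E}(\gamma)|. \]
\end{lem}

\begin{proof}
Let $d=|\xi_{E}(\gamma)|$. The algebraic intersection number of $f$ with the core of $V$ is $\pm d$, so $F_{V}$ represents $\pm d$ times the class of a meridian disk in $H_{2}(V,T)$. Again $f^{-1}(T)$ is non-empty.

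Remove small open disks around the $m$ points of $f^{-1}(L)$ from $F_{V}$, and push what remains radially out of $N(L)$. We obtain a surface $F_{W}$ with a map to $(W,\partial W)$ which is dual to $\pm d\,\xi_{W}$. No component of $F_{W}$ is a disk, because $T$ is $\pi_{1}$-injective in $W$. Theorem \ref{gabai} gives $-\chi(F_{W})\ge d\,\theta$. Using \eqref{euler} and \eqref{outside},
\[ m-1=-\chi(F_{W})-\chi(F_{E})\ge d\,\theta. \]
Since $\ell(\gamma)\ge m$, the lemma follows.
\end{proof}

\section{Relationship between length and area}\label{areas}

The next theorem is a discrete version of the classical length--area method. Its one combinatorial ingredient is the standard construction of a potential on a weighted graph with no negative cycles.

\begin{thm}\label{lengtharea}
Let $Y\in\{W,E\}$, let $\xi\in H^{1}(Y;\Z)$ satisfy $\|\xi\|>0$, and let $\mu\ge 0$. Suppose that
\[ \ell(\gamma)>\mu\,|\xi(\gamma)| \]
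for every generic loop $\gamma$ in $Y$ with $\xi(\gamma)\ne 0$. Then $\area(Y)>\mu\,\|\xi\|$.
\end{thm}

\begin{proof}
Let $Y^{\circ}=Y\cap X^{\circ}$, and call the components of $Y^{\circ}\setminus C(D)$ \emph{chambers}. A loop inside a chamber has length zero, so by hypothesis $\xi$ vanishes on it.

Embed a finite connected graph $\Gamma$ in the interior of $Y^{\circ}$, away from $+\infty$, with one vertex in each chamber and one edge for each piece in $Y$. The edge crosses its piece once and is otherwise disjoint from the curtain. Orienting an edge is the same as co-orienting its piece. A closed walk in $\Gamma$ is a generic loop whose length is its number of edges. Conversely, a generic loop $\gamma$ in $Y$ determines a closed walk $\bar\gamma$, by recording the pieces it crosses and the direction of each crossing. Since the pieces are connected, $\gamma-\bar\gamma$ is homologous to a sum of loops inside chambers. Therefore
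\begin{equation}\label{walk}
\xi(\gamma)=\xi(\bar\gamma).
\end{equation}

\medskip
\noindent
\emph{Step 1: a bounded cochain.} As $\xi\ne 0$, equation \eqref{walk} shows that $\xi$ is non-zero on some simple cycle of $\Gamma$. Among the finitely many such cycles, choose one minimizing $\ell/|\xi|$. Let $a$ be its length and $b$ its value of $|\xi|$. Then $a$ and $b$ are positive integers with
\begin{equation}\label{ratio}
a/b>\mu.
\end{equation}
Every closed walk $\omega$ decomposes into simple cycles and backtracks, so
\begin{equation}\label{nonneg}
a\,\xi(\omega)\le b\,\ell(\omega).
\end{equation}

Represent $a\xi|_{\Gamma}$ by an integral $1$-cochain $\psi$. Thus $\psi(\bar e)=-\psi(e)$, where $\bar e$ is the reverse of the oriented edge $e$. Give $e$ the weight $b-\psi(e)$. By \eqref{nonneg}, no closed walk has negative weight. We may therefore fix a base vertex and let $u(v)\in\Z$ be the least weight of a walk from the base vertex to $v$. If $e$ runs from $v$ to $v'$, then $u(v')\le u(v)+b-\psi(e)$. In other words, the cochain
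\[ \varphi(e)=\psi(e)+u(v')-u(v) \]
satisfies $\varphi(e)\le b$. Applying this to both $e$ and $\bar e$ gives $|\varphi(e)|\le b$. Since $\varphi$ is cohomologous to $\psi$, equation \eqref{walk} gives
\begin{equation}\label{period}
\varphi(\bar\gamma)=a\,\xi(\gamma)
\end{equation}
for every generic loop $\gamma$ in $Y$.

\medskip
\noindent
\emph{Step 2: a surface.} For each edge $e$ of $\Gamma$, take $|\varphi(e)|$ copies of the corresponding piece, co-oriented in the direction in which $\varphi$ is positive. Together with the orientation of $Y$, this orients each copy.

Let $\sigma$ be a component of the intersection of a rod with $Y$. A small circle around $\sigma$ is null-homotopic in $Y$, so by \eqref{period} it crosses the copies algebraically zero times. This means that, among the rod sides of the copies which lie on $\sigma$, equally many induce each of the two orientations of $\sigma$. Glue them in oppositely oriented pairs. Doing this for every $\sigma$ produces a compact oriented surface $S$ with a map $(S,\partial S)\to(Y^{\circ},\partial Y^{\circ})$.

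Each copy of a $k$-gon is a disk, and each of its $k$ rod sides is glued to exactly one other side. It therefore contributes $1-k/2$ to the Euler characteristic, which is minus its area. By Lemma \ref{sum}, these contributions are all non-positive. Since each piece is used at most $b$ times,
\begin{equation}\label{complexity}
\chi_{-}(S)=-\chi(S)\le b\,\area(Y).
\end{equation}

If $B\subset Y$, some boundary circles of $S$ may map to $\partial B$. Cap them off with disks mapping into $B$. This does not increase $\chi_{-}$, and yields a map $(S',\partial S')\to(Y,\partial Y)$. By \eqref{period}, its algebraic intersection number with a generic loop $\gamma$ is $a\,\xi(\gamma)$. Generic loops generate $H_{1}(Y)$, so $S'$ is dual to $a\xi$.

\medskip
Theorem \ref{gabai} and \eqref{complexity} now give
\[ a\,\|\xi\|\le\chi_{-}(S')\le b\,\area(Y), \]
and the result follows from \eqref{ratio}.
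\end{proof}

\section{Bounding the crossing number}\label{final}

It remains to add up the areas on the two sides of $T$.

\begin{proof}[Proof of Theorem \ref{main}]
Choose $D$ with $n=c(L)$ crossings. Both $\|\xi_{W}\|=\theta$ and $\|\xi_{E}\|=2g(K)-1$ are positive, the first by Lemma \ref{theta}. Theorem \ref{lengtharea} and Lemma \ref{lengthW} give
\[ \area(W)>\eta\,\bigl(2g(K)-1\bigr)\,\theta, \]
while Theorem \ref{lengtharea} and Lemma \ref{lengthE} give
\[ \area(E)>\theta\,\bigl(2g(K)-1\bigr). \]
By Lemma \ref{sum}, the two areas add up to $c(L)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{sixg}]
Since $\eta\ge 2$ and $\theta\ge 1$, the integer $c(L)$ is greater than $6g(K)-3$.
\end{proof}

For the last corollary we use Cromwell's theorem that Seifert's algorithm gives a minimal genus surface when applied to a homogeneous diagram \cite{Cromwell}. So if $K$ has such a diagram with $n$ crossings and $s$ Seifert circles, then $2g(K)=n-s+1$. Recall that a braid word is \emph{homogeneous} if each generator occurs with only one sign. Its closure is then a homogeneous diagram.

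\begin{proof}[Proof of Corollary \ref{classes}]
Suppose first that $\eta\ge 2$. By Corollary \ref{sixg}, it is enough to show that $c(K)\le 6g(K)-2$.

If $K$ has a homogeneous diagram in which every Seifert circle meets at least three crossings, then $3s\le 2n$, and so
\[ 6g(K)-2=3n-3s+1>n\ge c(K). \]

If $K$ is the closure of a homogeneous braid in which the $i$th generator occurs $k_{i}\ge 1$ times, then $2g(K)=\sum_{i}(k_{i}-1)$. The crossings with $k_{i}=1$ are nugatory and can be removed, so
\[ c(K)\le\sum_{k_{i}\ge 2}k_{i}\le 2\sum_{i}(k_{i}-1)=4g(K)\le 6g(K)-2. \]
This includes the torus knots.

Finally, suppose that $\eta=1$ and $K=T(p,q)$ with $2\le p<q$, up to mirror image. This case is known (compare \cite{Diao}), and we recall the argument. Here $K$ is a connected summand of $L$, so $g(L)\ge g(K)$, and the bridge number of $L$ is at least $p$ \cite{Schubert}. The number $s$ of Seifert circles in a minimal diagram of $L$ is at least the braid index \cite{Yamada}, and hence at least $p$. Therefore
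\[ c(L)\ge 2g(L)+s-1\ge(p-1)(q-1)+p-1=q(p-1)\ge c(K). \qedhere \]
\end{proof}

\begin{ex}[Whitehead and Mazur patterns]
A Whitehead double with any number of twists has $w=0$, $\eta=2$ and $\theta=1$. It has at least $6g(K)-2$ crossings, although its own genus is one. The Mazur pattern has $w=1$ and $\eta=3$, so $\theta=2$ by Lemma \ref{theta}. Theorem \ref{main} gives $c(L)>8(2g(K)-1)$, eight times the bound of Freedman and He.
\end{ex}

\begin{ex}[Cables of $T(2,q)$]
Let $q\ge 3$ be odd. Take $\eta$ blackboard parallels of the standard diagram of $T(2,q)$, and join them into a cable knot $L$ using $\eta-1$ further crossings. Then $\theta=\eta-1$, and
\[ (\eta^{2}-1)(q-2)<c(L)\le\eta^{2}q+\eta-1. \]
The ratio of the two bounds tends to $1$ as $\eta$ and $q$ tend to infinity. So the right side of Theorem \ref{main} cannot be multiplied by any constant greater than $1$.
\end{ex}

Whenever a minimal meridian disk realizes the Thurston norm, Theorem \ref{main} reads
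\[ c(L)>(\eta^{2}-1)\bigl(2g(K)-1\bigr), \]
whatever the winding number. For other patterns $\theta$ can be much smaller than $\eta$, and we have not proved this inequality for them. The difficulty is that the surface built in Theorem \ref{lengtharea} may have positive genus, so that Lemma \ref{loop} does not apply to it.

\end{document}
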